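\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\PP}{{\mathfrak P}}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation and Assumptions}
\newtheorem{introremark}{Remark}

\begin{document}
\title[Undecidability of Function Fields]{Undecidability of Function Fields of Characteristic 0 over Non-Closed Fields of Constants}
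\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a one-variable function field over a field $C$ of characteristic $0$ which is neither algebraically closed nor real closed. We prove that the first-order theory of $K$, with finitely many parameters, is always undecidable. We also prove that Hilbert's Tenth Problem is undecidable over $K$ if $C$ contains the algebraic numbers, or if $C(\sqrt{-1})$ has a finite extension of degree divisible by $2$ or by $3$. The tools are the multidimensional van der Waerden theorem and the twists of an elliptic curve with complex multiplication.
\end{abstract}
\maketitle

\section{Introduction}

Hilbert's Tenth Problem (HTP) for a ring asks for an algorithm deciding which polynomial equations have solutions in that ring. By the work of Davis, Putnam, Robinson and Matiyasevich there is none for $\Z$. In \cite{MBS}, Moret-Bailly and Shlapentokh singled out three open cases: rings of integers of number fields, the field $\Q$ and other number fields, and arbitrary function fields of characteristic $0$. The first has since been settled \cite{KP,ABHS}, and a solution for $\Q$ has been announced \cite{OAI}. This paper concerns the third.

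Let $K$ be a one-variable function field over a field $C$ of characteristic $0$. The theorem of \cite{MBS} is that HTP is undecidable over every holomorphy ring of $K$ other than $K$, whatever $C$ may be. For $K$ itself, the results in the literature depend on special features of $C$. They cover formally real function fields \cite{Den78,MB}, constants contained in a $p$-adic field with $p$ odd \cite{KR95,MB,Eis07}, function fields of several variables over $\C$ \cite{KR92,Eis04}, and constants carrying a suitable valuation \cite{Dem}. Becher, Daans and Dittmann \cite{BDD} treated global fields of constants, and large fields with an extension of degree divisible by $4$. (A field is \emph{large} if every curve with a smooth rational point has infinitely many rational points.) Daans \cite{Daans} extended this to all large fields that are neither algebraically closed nor real closed, and asked whether largeness can be dropped, even for $K=C(t)$.

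To state our results, let $\Pi(C)$ be the set of primes dividing the degree of some finite extension of $C(\sqrt{-1})$. It is empty exactly when $C$ is algebraically closed or real closed. Let $C_0$ be the algebraic closure of $\Q$ in $C$.

\begin{introthm}\label{thm:H10}
Let $K$ be a one-variable function field over a field $C$ of characteristic $0$ which is neither algebraically closed nor real closed. Assume that
\begin{enumerate}
\item[(a)] $\Pi(C)$ contains $2$ or $3$, or
\item[(b)] $\sum_{r\in\Pi(C_0)}1/r<\infty$; this holds, for instance, if $C$ contains $\overline\Q$.
\end{enumerate}
Then there is a finitely generated subfield $K_0\subset K$ such that no algorithm decides whether a polynomial equation with coefficients in $K_0$ has a solution in $K$.
\end{introthm}

For the first-order theory no side condition is needed.

\begin{introthm}\label{thm:FO}
Let $K$ be a one-variable function field over a field of characteristic $0$ which is neither algebraically closed nor real closed. Then the theory of $K$, in the language of rings with finitely many suitable parameters, is undecidable.
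\end{introthm}

When $2\notin\Pi(C)$, the classical definitions of order by quadratic forms are unavailable. In this case we can define the integers themselves.

\begin{introthm}\label{thm:Z}
Let $K$ be a one-variable function field over a field $C$ of characteristic $0$ with $\Pi(C)\neq\emptyset$ and $2\notin\Pi(C)$. Then $\Z$ is first-order definable in $K$ with parameters. If moreover $C$ contains $\overline\Q$, then $\Z$ is Diophantine over $K$.
\end{introthm}

\begin{introremark}
We do not settle the whole problem raised in \cite{MBS}. Our methods say nothing about $\C(t)$, where even first-order undecidability is open; see \cite{DF,CFTY} for recent progress. They also do not apply to non-real function fields over real closed fields. Apart from these cases, Theorem \ref{thm:H10} and \cite{Daans} leave HTP open only when $C$ is not large, $2,3\notin\Pi(C)$, and the series in (b) diverges. We know of no field with these three properties. Theorems \ref{thm:FO} and \ref{thm:Z} apply to any that exist.
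\end{introremark}

The outline is as follows. As in Denef \cite{Den78}, integers are represented by endomorphisms of an elliptic curve. As in Kim and Roush \cite{KR92}, multiplication is recovered from proportional pairs of points. To recognize such pairs we must certify that the order of a function at a prime is divisible by some $\ell\in\Pi(C)$, and we use norm equations for this, in the tradition of \cite{Rum}. Over a general $C$ there is no local-global principle with which to solve these equations. For $\ell=2,3$ we solve them explicitly, by factoring division polynomials in the manner of Gauss and Eisenstein. When $2\notin\Pi(C)$, we show that a fixed family of covers of the line can be made to have rational points over any given finite subset of $C^\times$ while staying inert over $0$. This follows from a coloring argument. Ramsey theory was used earlier in field arithmetic, for finitely generated Galois groups, by Im and Larsen \cite{IL}.

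\section{Diophantine Preliminaries.}\label{sec:dioph}

A subset of $K^n$ is \emph{Diophantine} if it is a projection of the solution set of finitely many polynomial equations over $K$. Conjunctions, disjunctions and inequations may be used freely. Since $K$ is not algebraically closed, a system can be replaced by one equation. We say that \emph{HTP is undecidable over $K$} if the conclusion of Theorem \ref{thm:H10} holds.

\begin{remark}\label{rem:ext}
An equation over a finite $K$-algebra with a given basis becomes a system over $K$ when written in coordinates (see \cite[Section 2]{MBS}). This remains true if the structure constants depend on unknowns. In particular, it suffices to prove the conclusions of our theorems for a finite extension of $K$. Points of a Weierstrass cubic are represented by homogeneous coordinates, and the group law is then Diophantine.
\end{remark}

\begin{notation}
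\leavevmode
\begin{itemize}
\item Let $\omega$ be a primitive cube root of unity, $k=\Q(\omega)$ and $\OO=\Z[\omega]$. We assume $k\subset C$.
\item For $b\in C^\times$, let $E_b$ be the elliptic curve $y^2=z^3+b$, with origin $O$. We identify its endomorphism ring with $\OO$ through the action on the tangent space at $O$.
\item Densities of sets of primes are taken relative to the set of all primes.
\end{itemize}
\end{notation}

We use Denef's theorem \cite{Den75} that $\Z$ is Diophantine over $\OO$, so that HTP is undecidable over $\OO$. It will be convenient to run several copies of a computation at once, and to allow a few of them to be wrong.

\begin{definition}
A \emph{frame} of length $N$ consists of $b_1,\dots,b_N\in C^\times$ such that $G=\prod_iE_{b_i}(C)$ is Diophantine over $K$, and a point $\eta=(\eta^1,\dots,\eta^N)\in G$ whose components have infinite order. Let $\Sigma\subset\OO$ and $c\geq0$. A \emph{multiplier for $\Sigma$ with $c$ errors} is a Diophantine set $\calR\subset G^4$ with the following properties.
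\begin{enumerate}
\item[(M1)] If $\alpha\in\Sigma$ and $\beta_1,\beta_2\in\OO\setminus\{0\}$ with $\beta_1\neq\pm\beta_2$, then $(\beta_1\eta,\beta_2\eta,\alpha\beta_1\eta,\alpha\beta_2\eta)\in\calR$.
\item[(M2)] If $(\gamma_1,\gamma_2,\delta_1,\delta_2)\in\calR$, then for all but at most $c$ indices $i$ there is $\alpha_i\in\OO$ with $\delta_1^i=\alpha_i\gamma_1^i$ and $\delta_2^i=\alpha_i\gamma_2^i$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le:sum}
If $S$ is a set of primes of positive upper density, then $\Z=S+S-S-S+T$ for some finite set $T$.
\end{lemma}

\begin{proof}
This is Schnirelmann's argument. Let $r(n)$ count the representations of $n$ as a sum of two primes. Then $\sum_{n\leq 2X}r(n)^2\ll X^3/\log^4X$ by \cite[Chapter 7]{Nat}. By Cauchy--Schwarz, $A=S+S$ has positive upper density in the positive integers. Hence there is a maximal family of pairwise disjoint translates $A+t$, $t\in T$, and it is finite. For every $n\in\Z$, the set $A+n$ meets one of these translates.
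\end{proof}

\begin{proposition}\label{prop:red}
Fix a set $S$ of primes of positive upper density, and integers $m\geq1$ and $c\geq0$. Given a system of equations over $\OO$, one can compute an integer $N$ (equal to $1$ if $c=0$) with the following property. From Diophantine definitions of a frame of length $N$ and of a multiplier for $mS$ with $c$ errors, one can compute a system which is solvable in $K$ if and only if the given system is solvable in $\OO$.

In particular, if a frame of length $1$ has a multiplier for $mS$ with no errors, then HTP is undecidable over $K$.
\end{proposition}

\begin{proof}
A finite set has a multiplier with no errors. From multipliers for $\Sigma$ and $\Sigma'$ we get one for $\Sigma\pm\Sigma'$ by adding or subtracting the last two entries. If $0\notin\Sigma$, we get one for $\Sigma\Sigma'$ by composing the two relations on $G^2$. In both cases the numbers of errors add. By Lemma \ref{le:sum}, $\Z$ is the sum of $mS+mS-mS-mS$ and a finite set. As $\OO=\Z+\omega\Z$, we obtain a multiplier $\calR$ for $\OO$ with $8c$ errors.

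Rewrite the given system, in unknowns $v_1,\dots,v_n$, so that each equation has the form $v_r=1$, $v_r+v_s=v_t$ or $v_rv_s=v_t$. Suppose that $n'$ equations are of the last kind, and put $N=8c(n+n')+1$. Introduce unknowns $\delta_1,\dots,\delta_n\in G$, subject to $(\eta,2\eta,\delta_r,2\delta_r)\in\calR$ for all $r$. Translate the first two kinds of equation into $\delta_r=\eta$ and $\delta_r+\delta_s=\delta_t$, and the third into
\[
(\eta,\delta_s,\delta_r,\delta_t)\in\calR\quad\text{or}\quad(\delta_s,\delta_t)=(\epsilon\eta,\epsilon\delta_r)\ \text{ for some }\epsilon\in\{0,1,-1\}.
\]
By (M1), a solution $(v_r)$ over $\OO$ gives the solution $\delta_r=v_r\eta$.

Conversely, a solution $(\delta_r)$ involves at most $n+n'$ elements of $\calR$, so some index $i$ is exceptional in (M2) for none of them. Then $\delta_r^i=v_r\eta^i$ with $v_r\in\OO$. Since $\eta^i$ has infinite order, $\OO\eta^i$ is a free $\OO$-module, and the $v_r$ satisfy the given equations.
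\end{proof}

\section{Facts on Constant Fields and Elliptic Curves.}\label{sec:fields}

\begin{lemma}\label{le:Pi}
If $\ell\in\Pi(C)$, then $C$ has a finite extension $C'$ containing $\mu_\ell$ such that every finite extension of $C'$ has an element which is not an $\ell$-th power. The sets $\Pi(C)$ and $\Pi(C_0)$ do not change when $C$ is replaced by a finite extension, and $\Pi(C_0)\subset\Pi(C)$.
\end{lemma}

\begin{proof}
Some finite Galois extension of $C(\sqrt{-1})$ containing $\mu_\ell$ has an automorphism of order $\ell$. Its fixed field $C'$ contains $\mu_\ell$, and by Kummer theory it contains an element $a$ which is not an $\ell$-th power. Since $\sqrt{-1}\in C'$, all the polynomials $T^{\ell^j}-a$ are irreducible over $C'$ \cite[VI, Theorem 9.1]{Lang}. So no finite extension of $C'$ is closed under taking $\ell$-th roots. This proves the first assertion, and also that $\Pi(C)$ cannot shrink in a finite extension. Clearly it cannot grow.

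Since $C/C_0$ is regular, $[CC_1:C]=[C_1:C_0]$ for every finite extension $C_1/C_0$. Hence $\Pi(C_0)\subset\Pi(C)$, and a finite extension of $C$ changes $C_0$ only by a finite extension.
\end{proof}

By this lemma and Remark \ref{rem:ext}, we are free to make finite extensions of constants.

\begin{notation}\label{not:K}
We make the following assumptions. They persist under further finite extensions of constants.
\begin{itemize}
\item $C$ is algebraically closed in $K$. It contains $k$, $\sqrt{-1}$, and the sixth roots of all units of $\OO[1/6]$.
\item Every homomorphism over $\overline C$ from the Jacobian $J$ of $K$ to $E_1$ is defined over $C$.
\item We are given $x\in K$ of odd degree $d$, whose zeros and poles are simple and of degree one.
\end{itemize}
To find $x$, first arrange that $K$ has a prime of degree one, and take a function of odd degree by Riemann--Roch. Compose it with a M\"obius transformation so that it is unramified over $0$ and $\infty$, and extend the constants again.
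\end{notation}

\begin{notation}\label{not:pair}
Let $E=E_b$. Call a pair $\gamma_1,\gamma_2\in E(C)$ \emph{admissible} if $2\gamma_1\neq O$, $2\gamma_2\neq O$ and $\gamma_1\neq\pm\gamma_2$. To such a pair we attach
\[
w=\frac{z(\gamma_1)+z(\gamma_2)\,x}{1+x},\qquad F=C(x)\bigl(\sqrt{w^3+b}\bigr),\qquad L=K\bigl(\sqrt{w^3+b}\bigr),
\]
and the point $P=(w,\sqrt{w^3+b})\in E(F)$. Since $C(w)=C(x)$, the field $F$ is the function field of $E$, and $P$ is the generic point. Since $d$ is odd, $[L:K]=2$ and $[L:F]=d$. Let $\iota$ generate $\mathrm{Gal}(L/K)$, and put
\[
E(L)^-=\{R\in E(L)\mid \iota R=-R\}.
\]
This group contains $\OO P$.

View $\gamma_1,\gamma_2$ as primes of $F$. They are unramified over $C(x)$ and lie above $x=0$ and $x=\infty$. Hence both split completely in $L$. The completion of $L$ at a prime above $\gamma_1$ (resp.\ $\gamma_2$) is the completion of $K$ at a zero (resp.\ pole) of $x$.
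\end{notation}

We have no control over the rank of $E(L)^-$. The next lemma makes such control unnecessary.

\begin{lemma}\label{le:trace}
Let $R\in E(L)^-$ and $\delta_1,\delta_2\in E(C)$. Suppose that $R(\PP)-\delta_j\in E[6]$ for $j=1,2$ and all primes $\PP$ of $L$ above $\gamma_j$. Then there is $\alpha\in\OO$ with $6d\,\delta_j=\alpha\gamma_j$ for $j=1,2$.
\end{lemma}

\begin{proof}
The trace $\Tr_{L/F}R\in E(F)$ is a morphism $E\to E$, so it equals $\alpha_0P+\tau$ with $\alpha_0\in\OO$ and $\tau\in E(C)$. It is negated by $\iota$, so $2\tau=O$. Its value at $\gamma_j$ is the sum of the $d$ points $R(\PP)$ with $\PP$ above $\gamma_j$. Multiplying by $6$ gives $6\alpha_0\gamma_j=6d\,\delta_j$.
\end{proof}

\section{The Primes 2 and 3.}\label{sec:23}

In this section we prove Theorem \ref{thm:H10} under hypothesis (a).

\begin{notation}
\leavevmode
\begin{itemize}
\item Fix $\ell\in\{2,3\}\cap\Pi(C)$.
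\item On $E_b$, let $g=y$ and $e=3$ if $\ell=2$, and let $g=z$ and $e=2$ if $\ell=3$. The only pole of $g$ is $O$, and its order $e$ is prime to $\ell$. The zeros of $g$ are simple. They are the nonzero points of $E_b[2]$, resp.\ of $E_b[\sqrt{-3}]$.
\item We are in \emph{Case I} if the image of $k^\times$ in $C^\times/C^{\times\ell}$ is finite. We then extend the constants so that $k^\times\subset C^{\times\ell}\neq C^\times$, using Lemma \ref{le:Pi}. Otherwise we are in \emph{Case II}.
\end{itemize}
\end{notation}

\begin{lemma}\label{le:Gamma}
There are a Diophantine group $\Gamma$ with $K^{\times\ell}\subset\Gamma\subset K^\times$ and a set $S$ of primes of positive upper density such that:
\begin{enumerate}
\item $\ell\mid\ord_\pp\kappa$ for every $\kappa\in\Gamma$ and every prime $\pp$ of $K$ of degree one;
\item every $p\in S$ satisfies $p\equiv7\pmod{36}$ and $p=\pi\bar\pi$ with $\pi,\bar\pi\in\OO\cap\Gamma$.
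\end{enumerate}
In Case I we can, and do, take $\Gamma=K^{\times\ell}$.
\end{lemma}

\begin{proof}
In Case I take all primes $p\equiv7\pmod{36}$.

In Case II, the elements of $k^\times$ that are $\ell$-th powers in the completions above $2$ and $3$ form a subgroup of finite index. It therefore contains some $b_0\notin C^{\times\ell}$. Multiplying by an $\ell$-th power, we may assume that $b_0\in\OO$ is prime to $6$. Let $\Gamma$ be the group of nonzero norms from $K(\sqrt[\ell]{b_0})$. Primes of degree one are inert in this extension, which gives (1).

Let $M=b_0\bar b_0$. Consider the prime elements $\pi\in\OO$ of prime norm with
\[
\pi\equiv3+\omega\pmod{36},\qquad \pi\equiv1\pmod M.
\]
Their norms are congruent to $7$ modulo $36$. They form a set $S$ of positive density, by the prime number theorem for ray classes. The $\ell$-th power Hilbert symbol $(\pi,b_0)_v$ is trivial at the places $v\mid 6$ by the choice of $b_0$, at $v\mid b_0$ by the congruence, and at all $v\nmid 6b_0\pi$. By reciprocity it is trivial at $\pi$ too. By Hasse's norm theorem, $\pi$ is a norm from $k(\sqrt[\ell]{b_0})$, so $\pi\in\Gamma$. The same argument applies to $\bar\pi$.
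\end{proof}

The point of the next lemma is that $\kappa$ does not depend on $b$.

\begin{lemma}\label{le:norm}
Let $\pi$ be either of the two factors of a prime $p\in S$ given by Lemma \ref{le:Gamma}. There is $\kappa\in k^\times\cap\Gamma$ such that, for every $b\in C^\times$, the function
\[
Q\longmapsto \pi^e\,\frac{g(\pi Q)}{g(Q)}
\]
on $E_b$ is a norm from the algebra $C(E_b)[T]/(T^\ell-\kappa b)$.
\end{lemma}

\begin{proof}
Let $\theta:(\OO/\pi)^\times\to\mu_\ell$ be the power residue character, $\theta(t)\equiv t^{(p-1)/\ell}$. Since $(p-1)/6\equiv1\pmod 6$, we have $\theta(\zeta)=\zeta^{6/\ell}$ for $\zeta\in\mu_6$.

The absolute Galois group of $k$ acts on $E_1[\pi]\cong\OO/\pi$ by a character $\rho$, unramified outside $6p$. The absolute Galois group of $C$ acts on $E_b[\pi]$ by $\rho\chi_b^{\epsilon}$. Here $\chi_b(\sigma)=\sigma(b^{1/6})/b^{1/6}$, and the sign $\epsilon=\pm1$ does not depend on $b$. Choose $\kappa\in k^\times$ so that $\theta\circ\rho$ is the $\ell$-th root Kummer character of $\kappa^\epsilon$. Modulo $\ell$-th powers, $\kappa$ is a product of powers of $\pi$, $\bar\pi$ and units of $\OO[1/6]$. Hence $\kappa\in\Gamma$. The character $\theta\circ(\rho\chi_b^\epsilon)$ is the Kummer character of $(\kappa b)^\epsilon$, so it cuts out the field $C'=C(\sqrt[\ell]{\kappa b})$.

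If $C'=C$, the algebra is split and every function is a norm. Otherwise let $\xi_0$ generate $E_b[\pi]$, and put
\[
\varphi(Q)=\prod_{t\in\ker\theta}\frac{g(Q-t\xi_0)}{g(-t\xi_0)}.
\]
This function is defined over $C'$, and its conjugates are the analogous products over the cosets of $\ker\theta$. Its norm is thus the product of $g(Q-\xi)/g(-\xi)$ over all nonzero $\xi\in E_b[\pi]$. Since $\pi$ permutes the zeros of $g$, this product has the same divisor as $\pi^eg(\pi Q)/g(Q)$. Both functions take the value $1$ at $O$, so they are equal.
\end{proof}

\begin{lemma}\label{le:frame}
Let $a\in C^\times\setminus C^{\times\ell}$. There is $b\in a\,k(a)^{\times\ell}$ such that $E_b(k(a))$ contains a point of infinite order. For $a\in k$, such a $b$ and such a point can be computed from $a$. Moreover $E_b(K)=E_b(C)$.
\end{lemma}

\begin{proof}
For $s\neq0,-1$ and $b=s^2(1+s)^3$, the curve $E_b$ has the point $(z,y)=(s(1+s),s(1+s)^2)$. It corresponds to a point of $E_1$ with $z^3=s$. The torsion points of $E_1$ are algebraic, and only finitely many have degree below a given bound. So our point is torsion for only finitely many $s\in k(a)$. Take $s=av^2-1$ if $\ell=2$, and $s=a^2v^3$ if $\ell=3$, with $v\in\Z$ chosen to avoid the excluded values. Then $b\in a\,k(a)^{\times\ell}$. For $a\in k$ the excluded values form one fixed finite list, so the choice is effective.

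A nonconstant point of $E_b(K)$ would give a nonzero homomorphism $h:J\to E_b$ over $C$. Let $\psi:E_b\to E_1$ be the standard isomorphism over $C(b^{1/6})\neq C$. Some Galois conjugate of $\psi$ is $\zeta\psi$ with $1\neq\zeta\in\mu_6$. But $\psi h$ is defined over $C$ by \ref{not:K}. Hence $(\zeta-1)\psi h=0$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:mult23}
Consider a frame in which $b_1,\dots,b_N$ have distinct nontrivial classes in $C^\times/C^{\times\ell}$. It has a multiplier for $36d^2S$, with no errors in Case I and with $4d$ errors in Case II. A Diophantine definition of the multiplier can be computed from the frame.
\end{proposition}

\begin{proof}
Let $\calR_0$ be the set of $(\gamma_1,\gamma_2,\delta_1,\delta_2)\in G^4$ satisfying the following two conditions.
\begin{itemize}
\item Each pair $\gamma_1^i,\gamma_2^i$ is admissible. Let $L_i$ and $P_i$ be attached to it as in \ref{not:pair}.
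\item There are $\kappa,\lambda\in\Gamma$ and $R_i\in E_{b_i}(L_i)^-$ such that, for all $i$ and for $j=1,2$, we have $R_i\neq\delta_j^i$ and
\begin{equation}\label{eq:cert}
\lambda\,\frac{g(R_i-\delta_j^i)}{g(P_i-\gamma_j^i)}\quad\text{is a nonzero norm from }L_i[T]/(T^\ell-\kappa b_i).
\end{equation}
\end{itemize}
This set is Diophantine by Remark \ref{rem:ext}. Put
\[
\calR=\{(\gamma_1,\gamma_2,6d\,\delta_1,6d\,\delta_2)\mid(\gamma_1,\gamma_2,\delta_1,\delta_2)\in\calR_0\}.
\]
Let $\Sigma$ consist of the factors $\pi,\bar\pi$ of the primes in $S$. We claim that $\calR$ is a multiplier for $6d\,\Sigma$, with no errors in Case I and $2d$ errors in Case II. Composing $\calR$ with itself then proves the proposition.

For (M1), let $\pi\in\Sigma$, $\gamma_j=\beta_j\eta$ and $\delta_j=\pi\gamma_j$. The pairs $\gamma_1^i,\gamma_2^i$ are admissible. Take $R_i=\pi P_i$, $\lambda=\pi^e$, and $\kappa$ as in Lemma \ref{le:norm}. That lemma, applied to the generic point $Q=P_i-\gamma_j^i$, gives (\ref{eq:cert}).

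For (M2), take an element of $\calR_0$ with witnesses $\kappa,\lambda,R_i$. Call $i$ exceptional if $\kappa b_i$ is an $\ell$-th power in the completion $K_\pp$ for one of the $2d$ zeros and poles $\pp$ of $x$. A constant which is an $\ell$-th power in $K_\pp\cong C((t))$ is one in $C$. So each $\pp$ accounts for at most one exceptional index. In Case I there is none, since $\kappa\in K^{\times\ell}$.

Suppose that $i$ is not exceptional, and let $\PP$ be a prime of $L_i$ above $\gamma_j^i$. The completion at $\PP$ is one of the fields $K_\pp$. There $\kappa b_i$ has order divisible by $\ell$ and is not an $\ell$-th power, so $T^\ell-\kappa b_i$ defines an unramified field extension of degree $\ell$. Hence the function in (\ref{eq:cert}) has order divisible by $\ell$ at $\PP$. So does $\lambda$, while $\ord_\PP\, g(P_i-\gamma_j^i)=-e$. Therefore $g(R_i-\delta_j^i)$ has a zero or a pole at $\PP$, and $R_i(\PP)-\delta_j^i$ is killed by $6$. Lemma \ref{le:trace} now gives (M2).
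\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:H10} under hypothesis (a).} In Case I, Lemma \ref{le:frame} gives a frame of length $1$, and we apply Propositions \ref{prop:mult23} and \ref{prop:red}.

In Case II, suppose that an algorithm decides solvability in $K$ for systems with coefficients in $K_0=k(x)$. It then tells us which elements of $k$ are $\ell$-th powers in $K$, or equivalently in $C$. Given $N$, we can therefore search $k^\times$ until we have $N$ elements with distinct nontrivial classes in $C^\times/C^{\times\ell}$. Lemma \ref{le:frame} turns them into a frame of length $N$ defined over $k$. Proposition \ref{prop:mult23} gives a multiplier with $4d$ errors, defined with coefficients in $K_0$. Since $4d$ does not depend on $N$, Proposition \ref{prop:red} yields an algorithm for HTP over $\OO$. This is a contradiction.\qed

\section{Constant Fields without Extensions of Even Degree.}\label{sec:odd}

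\begin{notation}\label{not:odd}
We keep \ref{not:K}, and assume from now on that $\Pi(C)\neq\emptyset$ and $2\notin\Pi(C)$. Thus every finite extension of $C$ has odd degree.
\begin{itemize}
\item Let $V_n$ be the vector space of polynomials in $C[T]$ of degree at most $n$.
\item Call $\Psi\in V_n$ \emph{regular} if it is separable of degree $n$. Its Galois group is then a subgroup of $S_n$, defined up to conjugacy.
\item For a prime $\ell$, call $\Psi$ \emph{$\ell$-free} if it is regular and its Galois group contains no $\ell$-cycle. Here an $\ell$-cycle fixes the remaining $n-\ell$ letters.
\end{itemize}
\end{notation}

\begin{lemma}\label{le:const}
$C$ is Diophantine over $K$.
\end{lemma}

\begin{proof}
This is the classical argument; compare \cite{Koe}. If $g_K$ is the genus of $K$, the curve $v^2=c^{2g_K+3}+1$ has genus $g_K+1$, so all its $K$-points are constant. Every $c\in C$ occurs, since $C$ is closed under square roots.
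\end{proof}

The following proposition is the main step.

\begin{proposition}\label{prop:ramsey}
After a finite extension of constants, there are a prime $\ell\in\Pi(C)$, an integer $n$ and a monic regular $\Phi\in V_n$, whose Galois group is generated by an $\ell$-cycle, with the following property.
\begin{enumerate}
\item[$(*)$] For every finite set $\Xi\subset C^\times$ there is $B\in V_n$ such that $\Phi+\xi B$ is $\ell$-free for all $\xi\in\Xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $\Pi(C)$ contains two primes $\ell_1<\ell_2$, and put $n=\ell_2$. By Lemma \ref{le:Pi} we may assume that $\mu_{\ell_j}\subset C$ and that there is $a_j\in C^\times\setminus C^{\times\ell_j}$, for $j=1,2$. Put
\[
\Phi_1=(T^{\ell_1}-a_1)\prod_{h=1}^{n-\ell_1}(T-h),\qquad \Phi_2=T^{n}-a_2.
\]
The Galois group of $\Phi_j$ is generated by an $\ell_j$-cycle.

We claim that every regular $\Psi\in V_n$ is $\ell_1$-free or $\ell_2$-free. Suppose that its Galois group $H$ contains an $n$-cycle. Then $H$ is transitive of prime degree. Its order is odd, so it is not doubly transitive. By Burnside's theorem \cite[Theorem 3.5B]{DM}, $H$ is a group of affine transformations of $\Z/n\Z$, so its nontrivial elements fix at most one letter. An $\ell_1$-cycle fixes $n-\ell_1\geq2$ letters. This proves the claim.

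Color $V_n$ with three colors: not regular; $\ell_1$-free; regular but not $\ell_1$-free. Polynomials of the third color are $\ell_2$-free. We use Gallai's multidimensional van der Waerden theorem \cite[Section 2.3]{GRS}: if a $\Q$-vector space is colored with finitely many colors and $X$ is a finite subset, then $v+mX$ is monochromatic for some vector $v$ and some integer $m\geq1$.

Suppose that $(*)$ fails for both pairs $(\ell_j,\Phi_j)$. Taking the union of two witnesses, we get one finite set $\Xi$ for which it fails for both. Let $X_0\subset V_n$ be the set of polynomials with coefficients in $\{0,\dots,2n-1\}$, and apply Gallai's theorem to
\[
X=X_0\cup\{\xi^{-1}\Phi_j\mid\xi\in\Xi,\ j=1,2\}.
\]
The polynomials that are not regular are the zeros of a nonzero form of degree $2n-1$, namely the leading coefficient times the discriminant. This form cannot vanish on the whole grid $v+mX_0$. Hence there is a $j$ such that all elements of $v+mX$ are $\ell_j$-free. With $B=v/m$ we have
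\[
\Phi_j+\xi B=\frac{\xi}{m}\,\bigl(v+m\,\xi^{-1}\Phi_j\bigr),
\]
which is $\ell_j$-free for every $\xi\in\Xi$. This is a contradiction.

It remains to treat $\Pi(C)=\{\ell\}$. We may assume that $\mu_\ell\subset C$ and that there is $a\in C^\times\setminus C^{\times\ell}$. Put $n=\ell$, $\Phi=T^\ell-a$ and $\Phi_0=\prod_{h=1}^{\ell}(T-h)$. The absolute Galois group of $C$ is a pro-$\ell$ group, so $C$ is large \cite{CT,Jar}. The equations
\[
\Phi_0(t_\xi)+\varepsilon\,\xi^{-1}\Phi(t_\xi)=0\qquad(\xi\in\Xi)
\]
define a curve which is \'etale over the $\varepsilon$-line at the point $\varepsilon=0$, $t_\xi=1$. So they are solvable in $C$ for infinitely many $\varepsilon\in C$. Choose such an $\varepsilon\neq0$ for which all the polynomials $\Phi_0+\varepsilon\xi^{-1}\Phi$ are regular. Each has degree $\ell$ and a root in $C$, so it is $\ell$-free. Take $B=\Phi_0/\varepsilon$.
\end{proof}

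Fix $\ell$, $n$ and $\Phi$ as in the proposition. We now turn $(*)$ into a partial definition of order.

\begin{proposition}\label{prop:nu}
There is an existential condition $\nu(u,f)$, with coefficients in $C$ and with some of its unknowns restricted to $C$, such that the following holds for every one-variable function field $L$ over $C$, every $u\in L$ transcendental over $C$, and every $f\in L$.
\begin{enumerate}
\item If $\nu(u,f)$ holds in $L$, then $f\neq0$, and $\ell\mid\ord_\PP f$ for every zero $\PP$ of $u$ whose degree is prime to $\ell$.
\item If $f=c\prod_{\xi\in\Xi}(u-\xi)^{m_\xi}$ with $c\in C^\times$, $\Xi\subset C^\times$ finite and $m_\xi\in\Z$, then $\nu(u,f)$ holds in $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $B\in V_n$, the polynomial $\Phi+uB\in L[T]$ is separable of degree $n$, because this is so at $u=0$. Let $\calA$ be its universal splitting algebra over $L$. It has a monomial basis with $n!$ elements. In this basis the multiplication and the action of $S_n$ are given by universal polynomials in the coefficients of the monic multiple of $\Phi+uB$. Put
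\[
\calB=\prod_H\calA^H,
\]
where $H$ runs over the subgroups of $S_n$ containing no $\ell$-cycle. This is the \'etale $L$-algebra corresponding to the Galois set $\Omega=\coprod_HS_n/H$. An $\ell$-cycle has no fixed point on $\Omega$. The norm of $\varphi=(\varphi_H)\in\calB$ is $\Nm\varphi=\prod_H\prod_{\tau\in S_n/H}\tau\varphi_H$.

Let $\nu(u,f)$ say that $f\neq0$ and
\begin{equation}\label{eq:nu}
f=\Nm\varphi\cdot v^\ell\cdot h(u)
\end{equation}
for some $B\in V_n$, $\varphi\in\calB$, $v\in L$, and some polynomial $h$ over $C$ with $h(0)\neq0$ and $\deg h\leq D$. The bound $D$ depends only on $n$ and $\ell$, and is specified below. This condition has the required form.

(1) Modulo $\PP$, the polynomial $\Phi+uB$ reduces to $\Phi$. Since $\deg\PP$ is prime to $\ell$, the Galois group of $\Phi$ over the residue field is still generated by an $\ell$-cycle. By Hensel's lemma, the splitting field of $\Phi+uB$ over $L_\PP$ is unramified, with the same group. This group acts freely on $\Omega$, so $\calB\otimes L_\PP$ is a product of unramified field extensions of degree $\ell$. Hence $\ell\mid\ord_\PP\Nm\varphi$. Since $h(u)$ is a unit at $\PP$, (1) follows.

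(2) It suffices to treat $L=C(u)$. Choose $B$ for $\Xi$ as in $(*)$. The algebra $\calB$ is a product of at most $|\Omega|$ function fields $F_s$. Each has degree at most $n!$ over $C(u)$, and is ramified over at most $2n$ geometric points of the $u$-line. So their genera $g_s$ are bounded by a number $g_0$ depending only on $n$.

For $\xi\in\Xi$, the Galois group of $\Phi+\xi B$ is one of the groups $H$, so it has a fixed point on $\Omega$. Thus one of the fields $F_s$ has a prime $\PP_\xi$ of degree one above $u=\xi$. Choose one such prime for each $\xi$. If $F_s$ carries none of the chosen primes, put $\varphi_s=1$. Otherwise let $\PP_{\xi_s}$ be one of them, let $\Delta_s=\sum m_\xi\PP_\xi$ be the sum over the chosen primes of $F_s$, and put $r_s=\deg\Delta_s-g_s$. By Riemann--Roch there is $\varphi_s\in F_s^\times$ with
\[
\mathrm{div}\,\varphi_s=\Delta_s-r_s\PP_{\xi_s}-\Delta_s',
\]
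where $\Delta_s'$ is effective of degree $g_s$. Put $\varphi=(\varphi_s)\in\calB$. Comparing divisors on the affine $u$-line gives
\[
f=\Nm\varphi\cdot h_1(u)\prod_s(u-\xi_s)^{r_s},
\]
where $h_1$ is a nonzero polynomial of degree at most $|\Omega|g_0$. By the proof of (1), the order of $h_1$ at $u=0$ is divisible by $\ell$. Move this power of $u$, and suitable $\ell$-th powers of the $u-\xi_s$, into $v^\ell$. We obtain (\ref{eq:nu}) with $D=|\Omega|(g_0+\ell)$.
\end{proof}

\section{Undecidability and Definability of the Integers.}\label{sec:end}

We keep the assumptions and notation of Section \ref{sec:odd}. By Lemma \ref{le:const} and Remark \ref{rem:ext}, the condition $\nu$ is Diophantine over $K$, whether it is interpreted in $K$ or in one of the fields $L$ of \ref{not:pair}.

\begin{lemma}\label{le:sieve}
Let $\Pi_0$ be a set of primes $r\geq5$ with $\sum_{r\in\Pi_0}1/r<\infty$. The primes $p\equiv1\pmod3$ such that no element of $\Pi_0$ divides $p-1$ have positive upper density.
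\end{lemma}

\begin{proof}
If we impose the condition only for $r\leq Y$, the density is at least
\[
\frac12\prod_{r\in\Pi_0}\Bigl(1-\frac1{r-1}\Bigr)>0,
\]
whatever $Y$ is. We bound the loss from the other $r$ by two standard sieve estimates \cite{HR}. Let $0<\varepsilon<1/2$ and let $X$ be large.

For $m\leq\sqrt X$, the number of primes $p\leq X$ with $(p-1)/m$ prime is $O(X/(\phi(m)\log^2X))$. Summing over $m\leq X^\varepsilon$, we see that $p-1$ has a prime factor exceeding $X^{1-\varepsilon}$ for $O(\varepsilon X/\log X)$ primes $p\leq X$. By the Brun--Titchmarsh inequality, the primes $r\in\Pi_0$ with $Y<r\leq X^{1-\varepsilon}$ exclude
\[
O\Bigl(\frac{X}{\varepsilon\log X}\sum_{r\in\Pi_0,\ r>Y}\frac1r\Bigr)
\]
primes $p\leq X$. The implied constants are absolute. Take $\varepsilon$ small, and then $Y$ large.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:H10} under hypothesis (b).} By Section \ref{sec:23} we may assume that $2,3\notin\Pi(C)$. Then Section \ref{sec:odd} applies, and $\ell\geq5$. The curve $E=E_{-2}$ has the point $\eta=(3,5)$ of infinite order. By Lemma \ref{le:const}, this is a frame of length $1$.

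Let $S$ be the set given by Lemma \ref{le:sieve} for $\Pi_0=\Pi(C_0)$. For $p\in S$, the Galois group of $C_0(E[p])/C_0$ embeds in $(\OO/p)^\times$. The latter has order $(p-1)^2$, which no element of $\Pi(C_0)$ divides. So the Galois group is trivial. Likewise $C(E[3])=C$, because the degree of this extension divides $48$. Thus $E[3p]\subset E(C)$.

Let $\calR_0$ be the set of $(\gamma_1,\gamma_2,\delta_1,\delta_2)\in E(C)^4$ such that $\gamma_1,\gamma_2$ is admissible and there is $R\in E(L)^-\setminus\{\delta_1,\delta_2\}$ for which
\[
\nu\Bigl(\frac1{z(P-\gamma_j)},\ \frac{z(R-\delta_j)}{z(P-\gamma_j)}\Bigr)\quad\text{holds in $L$ for }j=1,2.
\]
Let $\calR$ be obtained from $\calR_0$ by multiplying the last two entries by $6d$. We claim that $\calR$ is a multiplier for $6dS$ with no errors. Proposition \ref{prop:red} then finishes the proof.

For (M1), let $p\in S$, $\gamma_j=\beta_j\eta$ and $\delta_j=p\gamma_j$, and take $R=pP$. Put $Q=P-\gamma_j$ and $u=1/z(Q)$. The even function $z(pQ)/z(Q)$ lies in $C(u)$ and has the value $p^{-2}$ at $u=0$. Its zeros and poles on the affine $u$-line are images of points of $E[3p]$, so they lie in $C^\times$. Hence Proposition \ref{prop:nu}(2) applies.

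For (M2), let $\PP$ be a prime of $L$ above $\gamma_j$. It has degree one, and $\ord_\PP\,z(P-\gamma_j)=-2$ is prime to $\ell$. By Proposition \ref{prop:nu}(1), $z(R-\delta_j)$ has a zero or a pole at $\PP$. So $R(\PP)-\delta_j\in E[3]$, and Lemma \ref{le:trace} applies.\qed
\medskip

\noindent\emph{Proof of Theorem \ref{thm:Z}.} Since $K$ has a prime of degree one, it contains a function $t$ of degree prime to $\ell$. For $f\in K$ put
\[
A_f=\Bigl\{c\in C\ \Big|\ \nu\Bigl(t-c,\frac f{t-c}\Bigr)\text{ holds in }K\Bigr\}.
\]
For each $c\in C$, the function $t-c$ has a zero $\pp$ whose degree and multiplicity are both prime to $\ell$. If $c\in A_f$, Proposition \ref{prop:nu}(1) shows that $f\neq0$ and $\ord_\pp f\neq0$. Hence $A_f$ is always finite. Together with Proposition \ref{prop:nu}(2), this also shows that $A_f=A$ when $f=\prod_{c\in A}(t-c)$.

So the sets $A_f$ are exactly the finite subsets of $C$. An element $m\in K$ is a nonnegative integer if and only if
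\[
\exists f\ \bigl(0\in A_f\ \wedge\ \forall c\in A_f\ (c=m\ \vee\ c+1\in A_f)\bigr).
\]
This proves the first assertion.

Now assume that $C\supset\overline\Q$. Let $E=E_1$, and put
\[
F=C(x)\bigl(\sqrt{x^{-3}+1}\bigr),\qquad L=KF,\qquad P=\bigl(x^{-1},\sqrt{x^{-3}+1}\bigr).
\]
As before, $F$ is the function field of $E$ and $[L:K]=2$; define $\iota$ and $E(L)^-$ as in \ref{not:pair}. The prime $O$ of $F$ splits completely in $L$. The $d$ primes $\PP$ above it lie over the $d$ zeros of $x$, and are fixed by $\iota$. The odd function $s=z/y$ is a local parameter at $O$, and has poles at the points of order $2$.

Let $Z$ consist of $0$ and of those $c\in C$ for which there is $R\in E(L)^-\setminus E[2]$ such that
\[
\nu\Bigl(x,\ 1+\frac{\vartheta^\ell}{x}\Bigr)\text{ holds in }K,\qquad\text{where }\ \vartheta=\frac{s(R)}{s(P)}-c\in K.
\]
The set $Z$ is Diophantine. If $0\neq c\in\OO$, take $R=cP$. Then $\vartheta\in k(x)$ vanishes at $x=0$. So $1+\vartheta^\ell/x$ takes the value $1$ there, and its other zeros and poles are algebraic. By Proposition \ref{prop:nu}(2), $\OO\subset Z$.

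Conversely, let $0\neq c\in Z$, with witness $R$. If $\ord_\pp\vartheta\leq0$ at a zero $\pp$ of $x$, then $1+\vartheta^\ell/x$ has order $\ell\,\ord_\pp\vartheta-1$ there, contrary to Proposition \ref{prop:nu}(1). Hence
\[
s(R)\equiv c\,s(P)\pmod{\PP^2}
\]
at every $\PP$ above $O$. Since $\iota$ fixes $\PP$, we have $R(\PP)\in E[2]$, and therefore $R(\PP)=O$. Adding the $d$ local expansions in the formal group of $E$, we find that $\Tr_{L/F}R$ is an endomorphism of $E$ acting on the tangent space by $dc$. Thus $dc\in\OO$.

We have shown that $d\OO\subset dZ\subset\OO$. So $\OO$ is the sum of $dZ$ and a finite set, and it is Diophantine over $K$. By \cite{Den75}, so is $\Z$.\qed
\medskip

\noindent\emph{Proof of Theorem \ref{thm:FO}.} If $2\in\Pi(C)$, the existential theory is already undecidable, by Theorem \ref{thm:H10}(a). If $2\notin\Pi(C)$, the ring $\Z$ is definable in $K$ with finitely many parameters, by Theorem \ref{thm:Z}.\qed

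\end{document}
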